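\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\ind}{\mathbf{1}}

\begin{document}
\title{An $O(\log\log m)$-Approximation for Adaptive\\ Stochastic Load Balancing on Unrelated Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider assigning jobs with independent random runtimes to $m$ unrelated machines, where a runtime is revealed when its job is assigned. We give a polynomial-time policy whose expected makespan is within a factor $O(\log\log m)$ of the best adaptive policy, for arbitrary runtime distributions. The best previous factor was $O(\log m/\log\log m)$~\cite{EGMMZ23}, and no non-adaptive policy can improve on it~\cite{GKNS21}. Parts of our policy resemble the bounded overload and sieve ideas that Chawla, Hartline, Malec and Sivan~\cite{CHMS13} introduced for truthful scheduling.
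\end{abstract}

\section{Introduction}

We consider load balancing when the scheduler must commit a job to a machine before learning how long it will take. The runtime of each job on each machine has a known distribution, and the distributions on different machines need not be related. The scheduler picks a job and a machine, observes the runtime, and uses what it has seen to make its next choice. Its goal is to minimize the expected makespan, that is, the expected total runtime on the busiest machine.

There are two natural benchmarks for this problem.
\begin{description}
\item[non-adaptive optimum:] The best assignment fixed before any runtime is seen. It can be approximated within a constant factor~\cite{KRT00,GKNS21}.
\item[adaptive optimum:] The best policy that reacts to the runtimes it sees. This is the true optimum of the problem, and it is described by a decision tree of exponential size.
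\end{description}
Eberle, Gupta, Megow, Moseley and Zhou~\cite{EGMMZ23} showed how to compute a non-adaptive assignment within $O(\log m/\log\log m)$ of the adaptive optimum. For related machines they used adaptivity to obtain a constant factor. Their work leaves open whether an efficient policy can use adaptivity to beat $\log m/\log\log m$ on unrelated machines. We show that it can, by an exponential margin.

The barrier comes from balls and bins. Take $m$ identical machines and $m^2$ jobs, each with runtime $1$ with probability $1/m$ and runtime $0$ otherwise. Any fixed assignment has expected makespan $\Omega(\log m/\log\log m)$, while always choosing the least loaded machine gives $O(1)$.

Chawla, Hartline, Malec and Sivan~\cite{CHMS13} met the same barrier in mechanism design, and we take the names of our components from them. Their \emph{bounded overload} mechanism minimizes total work under a hard cap on every machine. Their \emph{sieve} disposes of most jobs with a threshold and passes the few that remain to a second stage. They analyze the cap through an auxiliary process in which the set of full machines is independent of the job being placed. Each of these ideas has a loose analogue in our policy, although we do not know the runtimes when we plan.

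The first task is to choose the caps. A machine that has been unlucky should receive only safe jobs from then on. We give each machine a \emph{level}, and at higher levels we measure jobs by a more pessimistic effective size. It is not clear that all the jobs still fit once some levels have risen. We prove that they usually do, provided the levels are independent and high levels are rare. The proof writes the execution of the optimal policy as an exact mixture of executions in which randomly chosen machines are unlucky.

The second task is to follow a plan that keeps changing. Every rise in level may produce a very different assignment, and successive assignments may keep returning to the same machine. We therefore work in $O(\log m)$ epochs and regard the assignment of each epoch as an \emph{offer} to each job. A job that takes its offer in a random epoch keeps expected loads constant, but this brings back the balls-and-bins tail. A sieve cuts the tail off. The jobs that it turns away form small connected components, on which a deterministic rule does well.

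This analysis of the sieve needs the offers to be independent of its random choices. On the face of it they are not: the choices determine which jobs run, which determines which machines are unlucky, which determines later offers. We break the cycle by raising levels more often than necessary. The probability that bad luck forces a rise is always below a fixed bound, and we add artificial rises to meet that bound exactly. The levels then follow a Markov chain that is independent of the sieve's choices.

\subsection*{Related work}

Kleinberg, Rabani and Tardos~\cite{KRT00} approximated the non-adaptive optimum on identical machines within a constant, using effective sizes and a split of runtimes into truncated and exceptional parts. We use both tools. Gupta, Kumar, Nagarajan and Shen~\cite{GKNS21} extended the result to unrelated machines, and showed that the two benchmarks can differ by $\Omega(\log m/\log\log m)$. Their algorithm chooses an effective-size parameter for each machine. Our levels play a similar role, but they are drawn at random, since chance decides which machines are unlucky. Other norms of the load vector are treated in~\cite{Mol19,IS20}.

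The closest work is that of Eberle et al.~\cite{EGMMZ23}, whose bound is, to our knowledge, the best previously known for our problem. It also covers routing, which ours does not. Even with deterministic runtimes, no factor below $3/2$ is possible unless P${}={}$NP~\cite{LST90}.

Several results concern other models of information. Sagnol and Schmidt genannt Waldschmidt~\cite{SS21} give an $O(\log\log m)$ bound on identical machines for policies with restricted adaptivity, in a model where runtimes are learned as time passes. Our theorem does not apply to that model. Alem\'an Espinosa et al.~\cite{AGIOS26} let each job reserve a few machines before the runtimes are revealed. Bansal, Prabhu, Singla and Sundaram~\cite{BPSS26} give an $O(\log\log m)$ ratio for graph balancing with i.i.d.\ arrivals, where each job is seen before it is assigned.

Our sieve is modeled on the online rounding algorithms of Lattanzi et al.~\cite{LLMV20} and Li and Xian~\cite{LX21}. They also round at random and then repair the small components that remain, following Beck~\cite{Bec91} and Alon~\cite{Alo91}. In their setting a job reveals all its options at once, whereas ours reveals them one at a time. Our repair rule is a pessimistic estimator~\cite{Rag88}, applied online as in~\cite{AAABN09}. Adjusting the probability of an event to a prescribed value is a familiar device in stochastic allocation, where it is often called attenuation~\cite{Ala14,AGM15}.

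\section{Preliminaries and main results}

There are $n$ jobs and $m$ machines. Job $j$ has a nonnegative random runtime $X_{ij}$ on machine $i$, whose distribution has finite support and is given explicitly. Runtimes of different jobs are independent. A \emph{policy} repeatedly places an unplaced job $j$ on a machine $i$ of its choice and then observes $X_{ij}$. Placements are final. We write $\OPT$ for the least expected makespan of any policy.

Let $W=\sum_j\min_i\E[X_{ij}]$. Every policy does expected total work at least $W$, and placing each job where its expected runtime is least does expected total work exactly $W$. Hence
\[
W/m\le\OPT\le W.
\]
We may therefore assume that $W>0$ and $m\ge16$. We fix the parameters
\[
R=100+\lceil\log_2m\rceil,\qquad T=6R,\qquad \tau=\lceil\ln 2T\rceil,\qquad K=\lceil\log_2R\rceil,
\]
and set $\theta_0=1$ and $\theta_k=2^k\tau$ for $k\ge1$. Both $\tau$ and $K$ are $O(\log\log m)$.

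The policy works with a guess $L$ for the optimum. While a guess is fixed, we measure time in units of $L$. The \emph{truncated runtime} $Y_{ij}\in[0,1]$ equals $\lceil nX_{ij}\rceil/n$ if $X_{ij}\le1$, and equals $0$ otherwise. The \emph{exceptional runtime} is $Z_{ij}=X_{ij}\ind[X_{ij}>1]$, and $z_{ij}=\E[Z_{ij}]$. Thus $X_{ij}\le Y_{ij}+Z_{ij}$. The \emph{size} of job $j$ on machine $i$ at level $k$ is
\[
b^k_{ij}=\frac1{\theta_k}\ln\E\big[e^{\theta_kY_{ij}}\big].
\]
Sizes lie in $[0,1]$ and are nondecreasing in $k$.\footnote{We treat $\exp$ and $\ln$ as elementary operations. Polynomial precision suffices, at some expense in the constants.} For a level vector $\kk=(k_1,\dots,k_m)$, let $\LP(\kk)$ be the following system in $x\ge0$:
\[
\sum_i x_{ij}=1\ \text{ for all }j,\qquad
\sum_j b^{k_i}_{ij}x_{ij}\le24\ \text{ for all }i,\qquad
\sum_{i,j}z_{ij}x_{ij}\le1 .
\]
Lowering levels preserves feasibility. Our policy has three components.

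\begin{description}
\item[minimum work] This rule places each remaining job on a machine where its expected runtime is least.

\item[bounded overload] Given $\kk$, this procedure solves $\LP(\kk)$ and rounds the solution. We use the theorem of Shmoys and Tardos~\cite{ST93}: if all sizes are at most $1$, a fractional assignment with machine loads at most $B$ can be rounded in polynomial time to an integral one with loads at most $B+1$ and no greater linear cost. We obtain an assignment of all $n$ jobs with total size at most $25$ on every machine, and with total $z$-cost at most $1$. It is a deterministic function of $\kk$.

\item[sieve] This is an algorithm for the following \emph{selection problem}. There are at most $T$ epochs. In each epoch every job is offered one machine, together with a size in $[0,1]$. The sizes offered on any one machine in one epoch sum to at most $25$. The algorithm \emph{requests} some of these offers. It then learns a set of machines that are \emph{void} for the epoch. Offers on these machines are void, and the others are \emph{valid}. A requested valid offer is \emph{accepted}. A job may have several accepted offers.
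\end{description}

\subsection{Main Results}

\begin{theorem}\label{thm:main}
For $n$ jobs with independent random runtimes on $m$ unrelated machines, there is a randomized polynomial-time policy with expected makespan $O(\log\log m)\cdot\OPT$.
\end{theorem}

The proof rests on two results. The first is the only property of the optimal policy that we use, apart from the bounds involving $W$.

\begin{theorem}\label{thm:lp}
Let $\kappa=(\kappa_1,\dots,\kappa_m)$ have independent coordinates, each equal to $k$ with probability $w_k=e^{-4\theta_k}$ for $1\le k\le K$, and equal to $0$ with the remaining probability $w_0$. If $L\ge32\,\OPT$, then $\LP(\kappa)$ is feasible with probability at least $7/8$.
\end{theorem}

\begin{theorem}\label{thm:sieve}
There is a randomized polynomial-time algorithm for the selection problem with the following guarantees, for every sequence of offers and void sets that is fixed in advance.
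\begin{enumerate}
\item[(a)] The largest total size accepted on any machine has expectation $O(\log\log m)$.
\item[(b)] With probability at least $1-1/m$, every job with at least $3R$ valid offers has an accepted offer.
\item[(c)] Each offer, valid or void, is requested with probability at most $2/R$.
\end{enumerate}
\end{theorem}

Theorems~\ref{thm:lp}, \ref{thm:sieve} and~\ref{thm:main} are proved in Sections~\ref{sec:lp}, \ref{sec:sieve} and~\ref{sec:policy}, respectively.

\subsection{Probabilistic Analysis}

We use three standard facts, proved for completeness in Section~\ref{sec:deferred}. The first is a Chernoff bound. The second bounds the chance that a random walk crosses a threshold at a given step. The third is the shattering argument of~\cite{Bec91,Alo91}. For a graph $H$, we write $H^r$ for the graph that joins distinct vertices at distance at most $r$.

\begin{lemma}\label{lem:chernoff}
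Let each of $S_1,\dots,S_m$ be a sum of independent random variables in $[0,\sigma]$, with $\E[S_i]\le\mu$. Then $\Pr[S_i>h]\le e^{(2\mu-h)/\sigma}$ and $\E[\max_iS_i]\le2\mu+\sigma\ln m$.
\end{lemma}

\begin{lemma}\label{lem:hazard}
Let $\theta>0$, and let $U_1,U_2,\dots$ be independent with $\E[e^{\theta U_t}]\le1$. Let $\nu$ be the first $t$ with $U_1+\dots+U_t>c$. If $e^{-\theta c}\le1/2$, then $\Pr[\nu=t\mid\nu\ge t]\le2e^{-\theta c}$ for every $t$.
\end{lemma}

\begin{lemma}\label{lem:shatter}
Let $H$ be a graph on $m$ vertices whose closed neighborhoods have at most $d$ vertices. Suppose a random set of vertices is marked, so that any $R$ pairwise nonadjacent vertices are all marked with probability at most $(16d^3)^{-R}$. Then, with probability at least $1-1/m$, every set of marked vertices that is connected in $H^2$ has fewer than $Rd$ members.
\end{lemma}

\section{The bounded overload assignment}\label{sec:lp}

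In this section we show that the bounded overload procedure usually succeeds at random levels. The idea is to watch the optimal policy in a world where the runtimes on machine $i$ are biased upward according to $k_i$. The policy cannot fit much size onto that machine before its work exceeds $1$. On the other hand, the biased worlds will average to the true one, so the policy must still finish its jobs in most of them. For the average to be exact, level $0$ receives whatever bias is needed to cancel the others.

Fix a deterministic optimal policy. Stop it immediately after the first placement, if any, that takes the total runtime on some machine above $1$. Let $A_{ij}$ be the indicator that the stopped policy places job $j$ on machine $i$. For every $i$,
\begin{equation}\label{eq:three}
\sum_jA_{ij}Y_{ij}\le3 ,
\end{equation}
since the earlier runtimes contribute at most $1$, their rounding at most $1$, and the last job at most $1$. For $1\le k\le K$ define
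\[
M_i^k=\exp\Big(\theta_k\sum_jA_{ij}\big(Y_{ij}-b^k_{ij}\big)\Big),
\qquad\text{and let}\qquad
M_i^0=\frac1{w_0}\Big(1-\sum_{k=1}^Kw_kM_i^k\Big).
\]
By~\eqref{eq:three}, $\sum_{k\ge1}w_kM_i^k\le\sum_{k\ge1}e^{-\theta_k}\le1/2$. Also $w_0\ge1/2$. Hence $0<M_i^0\le2$.

\begin{lemma}\label{lem:mix}
For every $\kk\in\{0,\dots,K\}^m$, the product $\prod_iM_i^{k_i}$ is the density of a probability distribution $Q_{\kk}$ on executions of the stopped policy. The average of $Q_\kappa$ over $\kappa$ is the true distribution.
\end{lemma}

\begin{proof}
Evaluate each $M_i^k$ after every step of the policy, using the placements made so far. For $k\ge1$, placing $j$ on $i$ multiplies $M_i^k$ by $e^{\theta_k(Y_{ij}-b^k_{ij})}$. This factor has conditional mean $1$, because $j$ and $i$ are chosen before the runtime is seen. So $M_i^k$ is a martingale starting at $1$, and by linearity so is $M_i^0$.

A step changes only the factor of $\prod_iM_i^{k_i}$ that belongs to the chosen machine. The product is therefore also a positive martingale starting at $1$, and it is a density. Finally, the average density is $\prod_i\sum_{k=0}^Kw_kM_i^k=1$.
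\end{proof}

Let $y_{ij}(\kk)$ be the expectation of $A_{ij}$ under $Q_{\kk}$. The next lemma holds for every level vector, however unlikely it is.

\begin{lemma}\label{lem:load}
For all $\kk$ and $i$, we have $\sum_jb^{k_i}_{ij}\,y_{ij}(\kk)\le12$.
\end{lemma}

\begin{proof}
First suppose $k_i=k\ge1$. Let $\psi(\theta)=\ln\E[e^{\theta Y_{ij}}]$. Under $Q_{\kk}$, given any history at which the policy places $j$ on $i$, the law of $Y_{ij}$ is its true law reweighted by $e^{\theta_k(Y_{ij}-b_{ij}^k)}$. Its conditional mean is $\psi'(\theta_k)$. Since $\psi$ is convex and $\psi(0)=0$, this is at least $\psi(\theta_k)/\theta_k=b^k_{ij}$. Hence, by~\eqref{eq:three},
\[
\sum_jb^k_{ij}\,y_{ij}(\kk)\le\E_{Q_{\kk}}\Big[\sum_jA_{ij}Y_{ij}\Big]\le3 .
\]

Now suppose $k_i=0$. Let $Q'$ have density $\prod_{i'\ne i}M_{i'}^{k_{i'}}$, which is a density by the same martingale argument. Under $Q'$, a job placed on machine $i$ has its true law given the history. So~\eqref{eq:three} gives $\sum_j\E[Y_{ij}]\,\E_{Q'}[A_{ij}]\le3$. We have $Q_{\kk}\le2Q'$ because $M_i^0\le2$. We also have $b^0_{ij}\le\E[e^{Y_{ij}}]-1\le2\E[Y_{ij}]$. The sum in the lemma is thus at most $2\cdot2\cdot3=12$.
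\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
In units of $L$ we have $\OPT\le1/32$. Let $f(\kk)$ be the probability under $Q_{\kk}$ that the stopping rule is triggered, and let $g(\kk)=\sum_{i,j}z_{ij}y_{ij}(\kk)$.

By Lemma~\ref{lem:mix}, $\E[f(\kappa)]$ is the true probability that the optimal policy has makespan above $1$. This is at most $1/32$. By the same lemma,
\[
\E[g(\kappa)]=\sum_{i,j}z_{ij}\E[A_{ij}]=\E\Big[\sum_{i,j}A_{ij}Z_{ij}\Big]\le\OPT\le\frac1{32}.
\]
The first inequality holds because only the last job placed by the stopped policy can have runtime above $1$.

By Markov's inequality, both $f(\kappa)$ and $g(\kappa)$ are at most $1/2$ with probability at least $7/8$. In that case $\sum_iy_{ij}(\kappa)\ge1-f(\kappa)\ge1/2$ for every $j$. Set $x_{ij}=y_{ij}(\kappa)/\sum_{i'}y_{i'j}(\kappa)$, so that $x\le2y(\kappa)$. By Lemma~\ref{lem:load} and the bound on $g(\kappa)$, this $x$ satisfies $\LP(\kappa)$.
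\end{proof}

\section{The sieve}\label{sec:sieve}

We now solve the selection problem. Call an offer \emph{light} if its size is at most $1/R$, and \emph{heavy} otherwise. Random choice suffices for light offers. Heavy offers need a cap, but each machine has few of them, which keeps the dependencies local. Let
\[
d=1000R^3,\qquad h=300+\ln(16d^3),\qquad N=d^3,\qquad \pi=(\ln N)/R .
\]
Both $h$ and $\ln N$ are $O(\log\log m)$, and $\pi<1$ because $R\ge100$.

Each job $j$ independently draws a uniform index $r_j\in\{1,\dots,R\}$. These indices are the only randomness of the algorithm. It applies three rules.

\begin{description}
\item[light offers] Job $j$ requests a light offer if exactly $r_j-1$ of its earlier light offers were valid.

\item[first stage] Job $j$ \emph{applies} with a heavy offer if exactly $r_j-1$ of its earlier heavy offers were valid. Each machine adds the sizes of its current applications to the sizes of all its earlier valid applications. If the sum is at most $h$, all its current applications are requested. Otherwise none is. A job whose application is valid but not requested is \emph{rejected}.

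\item[second stage] Each machine $i$ has a weight $u_i$ and each job $j$ has a weight $v_j$, all initially $1$. This rule handles the heavy offers made to a job after its rejection, until one of them is accepted. It takes the offers of an epoch one at a time. For an offer of machine $i$ to job $j$ with size $b$, let $\gamma=1+\pi(e^b-1)$. There are two possible updates:
\[
\text{request: }(u_i,v_j)\leftarrow(u_ie^b/\gamma,\ 0),\qquad\quad
\text{decline: }(u_i,v_j)\leftarrow\big(u_i/\gamma,\ v_j/(1-\pi)\big).
\]
The rule takes the action that leaves $u_i+v_j$ smaller. At the end of the epoch, all updates made for offers on void machines are undone.
\end{description}
A job has only one offer per epoch, so the updates for different machines within an epoch involve disjoint weights. Undoing some of them does not affect the rest.

Fix the sequence of offers and void sets. Let $G$ be the bipartite graph that joins a job to each machine on which it has a valid heavy offer. In $G$ a job has degree at most $6R$, and a machine has degree at most $25R\cdot T=150R^2$. Let $G'$ be the subgraph formed by the rejected jobs and all their edges.

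\begin{lemma}\label{lem:components}
Each job is rejected with probability at most $1/R$. With probability at least $1-1/m$, every component of $G'$ has at most $N$ vertices.
\end{lemma}

\begin{proof}
Let $S_i$ be the total size of the valid applications to machine $i$ over all epochs, and mark $i$ if $S_i>h$. A job can be rejected only at a marked machine.

Job $j$ makes at most one valid application, determined by $r_j$. Each offer is used to apply with probability at most $1/R$. So $S_i$ is a sum of independent variables in $[0,1]$, with mean at most $25T/R=150$. By Lemma~\ref{lem:chernoff}, $i$ is marked with probability at most $e^{300-h}=1/(16d^3)$. A union bound over the neighbors of a job in $G$ gives the first claim.

Let $H$ join two machines if they have a common neighbor in $G$. Its closed neighborhoods have at most $1+900R^3\le d$ vertices. The marks of pairwise nonadjacent machines depend on disjoint sets of indices, so they are independent. Thus Lemma~\ref{lem:shatter} applies. Suppose its conclusion holds.

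Consider a component of $G'$, and the machines at which its jobs were rejected. If two rejected jobs share a neighbor in $G$, then their rejecting machines are at distance at most $2$ in $H$. These marked machines therefore form a connected set in $H^2$, and there are fewer than $Rd$ of them. The component has at most $Rd\cdot150R^2$ jobs, and at most $Rd\cdot150R^2(1+6R)\le N$ vertices in all.
\end{proof}

\begin{lemma}\label{lem:second}
Suppose every component of $G'$ has at most $N$ vertices. Then the second stage accepts total size at most $301\ln N$ on each machine, and no job declines $R$ valid offers.
\end{lemma}

\begin{proof}
We may ignore void offers, since their updates are undone. If we requested with probability $\pi$ and declined otherwise, the expected values of $u_i$ and $v_j$ would be unchanged. Hence the chosen action does not increase $u_i+v_j$. The pair $ij$ is an edge of $G'$, so the total weight of each component never increases. Every weight is therefore at most $N$ at all times.

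A job that declined $R$ valid offers would have weight $(1-\pi)^{-R}>e^{\pi R}=N$, which is impossible.

For a machine $i$, each update has $\gamma\le e^{2\pi b}$, and the sizes offered on $i$ sum to at most $150R$. If the second stage accepts total size $a$ on $i$, then $N\ge u_i\ge e^{a-300\pi R}$. This gives $a\le301\ln N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sieve}]
For (a), we bound each of the three rules. A job accepts at most one light offer, determined by $r_j$. So the light size accepted on a machine is a sum of independent variables in $[0,1/R]$, with mean at most $150$. By Lemma~\ref{lem:chernoff}, its expected maximum over the machines is at most $301$. The first stage accepts at most $h$ on each machine. The second stage accepts at most $301\ln N$ with probability at least $1-1/m$, and it never accepts more than $150R$. The expected maximum of the total is at most
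\[
301+h+301\ln N+150R/m=O(\log\log m).
\]

For (b), suppose that the components of $G'$ have at most $N$ vertices, and consider a job with at least $3R$ valid offers. If at least $R$ of them are light, the $r_j$th such offer is accepted. Otherwise at least $2R$ are heavy, and the job applies with the $r_j$th of these. If it is rejected, at least $R$ valid heavy offers remain. By Lemma~\ref{lem:second}, one of them is accepted.

For (c), a given offer is requested only if $r_j$ takes one particular value or job $j$ is rejected. Each of these events has probability at most $1/R$.
\end{proof}

\section{The sieve and bounded overload policy}\label{sec:policy}

We now combine the two components. The policy makes a series of \emph{trials}, each with its own guess $L$. Define the \emph{slack} $c_k$ and the \emph{rise probability} $p_k$ of level $k$ by
\[
c_0=9\tau,\qquad c_k=9\ \ (k\ge1),\qquad p_k=2e^{-\theta_kc_k}=2e^{-9\cdot2^k\tau}.
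\]
A trial starts with every machine at level $0$ and with a fresh copy of the sieve. A \emph{period} of a machine is a maximal sequence of epochs that it spends at one level. Each of the $T$ epochs has four steps.

\begin{enumerate}
\item Run the bounded overload procedure on the current level vector $\kk$. If $\LP(\kk)$ is infeasible, \emph{abort} the trial. Otherwise, offer each job $j$ its assigned machine $i$, with size $b^{k_i}_{ij}$. All $n$ jobs take part, including those already placed.

\item Let the sieve make its requests. The jobs that request machine $i$ form its \emph{batch}.

\item Each machine $i$ processes its batch in a fixed order. If job $j$ is unplaced, we place it on $i$ and observe its runtime. If it is already placed, we place nothing and sample a runtime from the law of $X_{ij}$. Let $B_i$ be the total size of all batches of the current period, including the whole current batch. As soon as the truncated runtimes of the period, observed or sampled, sum to more than $B_i+c_{k_i}$, the machine \emph{trips} and drops the rest of its batch.

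\item Regard the batches of machine $i$ in its current period as fixed. Let $q_i$ be the probability that, on independent runtimes, it trips in this epoch, given that it did not trip earlier in the period. A machine that has tripped \emph{rises}. Any other machine rises with probability $(p_{k_i}-q_i)/(1-q_i)$. The machines that rise are void for this epoch, and their levels increase by one. If a level exceeds $K$, abort the trial.
\end{enumerate}
A trial that does not abort is \emph{complete}. It ends by placing all unplaced jobs with the minimum work rule.

Truncated runtimes are multiples of $1/n$, so $q_i$ can be computed by dynamic programming over their sum. A trial therefore takes polynomial time. Note that the sieve is told only which machines rise. It never learns a runtime, nor which jobs are actually placed. This is what makes the next lemma true.

Throughout the analysis of a trial, we condition on everything that happened in earlier trials.

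\begin{lemma}\label{lem:oblivious}
Step 4 always has $q_i\le p_{k_i}$. Given the sieve's indices and all earlier rises, the machines rise independently in each epoch, machine $i$ with probability exactly $p_{k_i}$. In particular, the whole sequence of offers and void sets is independent of the indices.
\end{lemma}

\begin{proof}
Whether a runtime is observed or sampled is decided before it is seen, and in either case it is a fresh draw from the law of $X_{ij}$. We may therefore generate the trial from a table of independent entries. The table has a draw of $X_{ij}$ for every machine $i$, job $j$ and epoch $t$, and a uniform variable for the coin of Step 4 for every machine and epoch.

Fix the indices, and fix a possible record of the rises in epochs $1,\dots,t-1$. Together they determine the levels, offers, batches, thresholds and values $q_i$ in epochs $1,\dots,t$. The record occurs exactly when each machine, fed these fixed batches, rises as the record says. This is an intersection of $m$ events that depend on disjoint parts of the table. The machines thus remain independent after conditioning on the record.

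The event for machine $i$ consists of conditions on its earlier periods, conditions on its coins in the current period, and the condition that it has not tripped in the current period. These also involve disjoint entries. So its conditional probability of tripping in epoch $t$ is $q_i$.

To bound $q_i$, let $k=k_i$, and let $U_s$ be the sum of $Y_{ij}-b^k_{ij}$ over the table entries of the $s$th batch of the period. These variables are independent, and $\E[e^{\theta_kU_s}]=1$. The machine trips at the first $s$ with $U_1+\dots+U_s>c_k$. Lemma~\ref{lem:hazard} gives $q_i\le p_k$. The coin is therefore well defined, and the machine rises with probability
\[
q_i+(1-q_i)\frac{p_k-q_i}{1-q_i}=p_k .
\]
This does not depend on the indices. Since the rises determine the offers and the void sets, the last claim follows.
\end{proof}

\begin{lemma}\label{lem:abort}
If $L\ge32\,\OPT$, the trial aborts with probability at most $1/4$.
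\end{lemma}

\begin{proof}
By Lemma~\ref{lem:oblivious}, the levels evolve as $m$ independent Markov chains. For the analysis, continue the chains for all $T$ epochs even if the trial aborts. To reach level $k\ge1$, a machine must rise from level $k-1$ in some epoch. Since $2T\le e^\tau$, this has probability at most
\[
Tp_{k-1}\le e^{\tau-9\cdot2^{k-1}\tau}\le e^{-8\cdot 2^{k-1}\tau}=e^{-4\theta_k}.
\]
As $\theta_{K+1}\ge R$, some level exceeds $K$ with probability at most $me^{-4R}\le1/8$.

The same bound shows that the final levels, capped at $K$, can be coupled to lie below the vector $\kappa$ of Theorem~\ref{thm:lp}. With probability at least $7/8$, $\LP(\kappa)$ is feasible. In that case so is every program that the trial meets.
\end{proof}

\begin{lemma}\label{lem:cost}
For any guess $L\ge W/m$, the jobs placed during the trial have expected makespan $O(L\log\log m)$.
\end{lemma}

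\begin{proof}
We work in units of $L$. By Lemma~\ref{lem:oblivious}, we may condition on the offers and void sets and apply Theorem~\ref{thm:sieve}. We bound three contributions.

\emph{Truncated runtimes.} In a period at level $k$, the truncated runtimes on machine $i$ sum to at most $B_i+c_k+1$, where $B_i$ is taken at the end of the period. Only the last epoch of a period can be void. So $B_i$ exceeds the size accepted in the period by at most $25$. Summing over periods, the truncated runtimes on $i$ total at most its accepted size plus
\[
\sum_{k=0}^K(c_k+26)=9\tau+9K+26(K+1)=O(\log\log m).
\]
By Theorem~\ref{thm:sieve}(a), the expected maximum over the machines is $O(\log\log m)$.

\emph{Exceptional runtimes.} A job is placed in Step 3 only if its offer was requested, and the request is made before the runtime is seen. The offers of one epoch have total $z$-cost at most $1$. By Theorem~\ref{thm:sieve}(c), the expected sum of the exceptional runtimes over all machines is at most $T\cdot2/R=12$.

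\emph{Minimum work.} Fix a job $j$. Given the past, each of its offers is void with probability at most $p_0\le1/8$. It therefore has at least $3R$ void offers with probability at most $2^{6R}8^{-3R}\le1/m$. In a complete trial it otherwise has at least $3R$ valid offers.

If one of its offers is accepted, then that machine did not trip and processed its whole batch, so $j$ has been placed. By Theorem~\ref{thm:sieve}(b), job $j$ is left to the minimum work rule with probability at most $2/m$. Its runtimes are independent of this event. The expected total work of that rule is thus at most $2W/m$, which is at most $2$ in units of $L$.
\end{proof}

It remains to choose the guesses.

\medskip
\noindent\textbf{Theorem~\ref{thm:main}.} \emph{For $n$ jobs with independent random runtimes on $m$ unrelated machines, there is a randomized polynomial-time policy with expected makespan $O(\log\log m)\cdot\OPT$.}

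\begin{proof}
Run trials with guesses $L_r=2^rW/m$ for $r=0,1,\dots$, until one is complete. If we reach a guess $L_r>W$, we replace that trial by the minimum work rule and stop. Its expected total work is at most $W<L_r$. There are $O(\log m)$ trials, so the policy runs in polynomial time.

By Lemma~\ref{lem:cost}, the expected makespan is at most
\[
O(\log\log m)\cdot\sum_rL_r\,\Pr[\text{trial $r$ is started}].
\]
Let $r^*$ be the first index with $L_{r^*}\ge32\,\OPT$. Since $L_0\le\OPT$, we have $L_{r^*}\le64\,\OPT$. The terms with $r\le r^*$ sum to at most $2L_{r^*}$. By Lemma~\ref{lem:abort}, trial $r^*+s$ is started with probability at most $4^{-s}$, so the remaining terms sum to at most $L_{r^*}$. The whole sum is at most $192\,\OPT$.
\end{proof}

\section{Deferred proofs}\label{sec:deferred}

\begin{proof}[Proof of Lemma~\ref{lem:chernoff}]
For $x\in[0,1]$ we have $e^x\le1+2x$. By independence, $\E[e^{S_i/\sigma}]\le e^{2\mu/\sigma}$. Markov's inequality gives the first bound. Jensen's inequality gives
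\[
\E[\max_iS_i]\le\sigma\ln\sum_i\E[e^{S_i/\sigma}]\le2\mu+\sigma\ln m .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hazard}]
The process $e^{\theta(U_1+\dots+U_t)}$ is a nonnegative supermartingale starting at $1$. Stopping it at $\min(\nu,t)$ gives $\Pr[\nu\le t]\le e^{-\theta c}$. Hence $\Pr[\nu=t]\le e^{-\theta c}$ and $\Pr[\nu\ge t]\ge1/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shatter}]
Suppose $\Gamma$ is a set of at least $Rd$ marked vertices that is connected in $H^2$. We grow a set $I\subseteq\Gamma$, starting from any one vertex. Call a vertex covered if it lies in the closed neighborhood of a member of $I$. While $|I|<R$, some vertex of $\Gamma$ is uncovered. By connectivity, some uncovered vertex of $\Gamma$ is within distance $2$ of a covered one, and we add it to $I$. This produces $R$ pairwise nonadjacent marked vertices that are connected in $H^3$.

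The graph $H^3$ has degree at most $d^3$. A connected set of $R$ vertices is specified by a root, by one of at most $4^R$ shapes for an ordered spanning tree, and by a choice of neighbor for each tree edge. There are thus at most $m(4d^3)^R$ such sets. The probability that $\Gamma$ exists is at most $m(4d^3)^R(16d^3)^{-R}=m4^{-R}\le1/m$.
\end{proof}

\section{Conclusions}

An efficient policy can capture most of the benefit of adaptivity on unrelated machines. The policy above also needs little coordination. It re-plans only $O(\log^2m)$ times, and between plans each machine decides when to stop from its own observations.

We have not determined the best achievable ratio. The factor $\log\log m$ arises twice, once from the number of levels and once from the sieve, so a better bound along these lines would have to improve both. Our policy also relies on choosing the order of the jobs. It would be interesting to approximate the best policy for a prescribed order, or for other norms of the load vector.

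\end{document}
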